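\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{problem}[equation]{Problem}
\newtheorem{definition}[equation]{Definition}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Spec}{\operatorname{Spec}}

\title{A sharp index bound for Sasaki-Einstein links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be a quasi-homogeneous polynomial of degree $d$ in $n+2\geq 4$ variables of weights $a_0\leq\dots\leq a_{n+1}$, with an isolated singularity, and put $I=\sum a_i-d$. We prove that the link of $f$ carries a Sasaki-Einstein metric whenever $0<2I\leq (n+1)a_0$. The bound is optimal in every dimension.
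\end{abstract}

\maketitle

\section{Introduction}

A Sasaki-Einstein manifold is a Riemannian manifold whose metric cone is K\"ahler and Ricci-flat. Since the work of Boyer, Galicki and Koll\'ar (\cite{BG00}, \cite{BGK05}), links of hypersurface singularities have been a principal source of examples.

Let $P=\mathbb{C}[x_0,\ldots,x_{n+1}]$, $n\geq 2$, be graded by positive integers $\deg x_i=a_i$ with $a_0\leq\dots\leq a_{n+1}$ and $\gcd(a_0,\ldots,a_{n+1})=1$. Let $f\in P$ be homogeneous of degree $d$, and assume that $V=\{f=0\}\subset\mathbb{C}^{n+2}$ has an isolated singularity at the origin. Its link is the $(2n+1)$-manifold $L_f=V\cap S^{2n+3}$, and its index is
\[I=a_0+\dots+a_{n+1}-d.\]
The quotient of $V\setminus\{0\}$ by $\mathbb{C}^*$ is an orbifold $(X,\Delta)$. Here $X\subset\mathbb{P}(a_0,\ldots,a_{n+1})$ is the hypersurface $f=0$ and $\Delta$ is the branch divisor, which vanishes if $X$ is well-formed. The orbifold is Fano exactly when $I>0$. We call a Sasakian metric on $L_f$ \emph{compatible} if its cone is $V\setminus\{0\}$ and its Reeb field generates the weighted circle action.

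\begin{theorem}[{\cite{Kob63}, \cite{BG00}}]\label{theorem:link}
Suppose that $I>0$. The link $L_f$ has a compatible Sasaki-Einstein metric if and only if $(X,\Delta)$ has an orbifold K\"ahler-Einstein metric.
\end{theorem}

Two classical criteria involve only the weights and the degree. The metric exists if $dI<\frac{n+1}{n}a_0a_1$ (see \cite{BG08}, \cite{Sp11}), a condition that forces $I<a_0$. It does not exist if $I>(n+1)a_0$, by the Lichnerowicz obstruction \cite{GMSY07}.

The range between the two has been explored family by family. Johnson and Koll\'ar began the study of $I=1$ for surfaces and threefolds (\cite{JK01a}, \cite{JK01b}). For surfaces see also \cite{Ar02}, \cite{CPS10}, \cite{KVW22} and \cite{WdP26}, and for terminal threefolds see \cite{CO24}. In arbitrary dimension there are results for Brieskorn--Pham polynomials (\cite{LST22}) and for weights dividing the degree (\cite{ST24}). Campo, Fujita, Sano and Tasin \cite{CFST26} treat $I=1$ when at most two weights exceed $1$. When all weights equal $1$, the metric is known to exist if $I\leq 2$ or $n\geq I^3$ (\cite{Fu19}, \cite{AZ22}, \cite{AZ23}), and in low degrees (see \cite{LX26}). On the other hand, there are K-unstable hypersurfaces whose index is well below the Lichnerowicz bound (\cite{KW21}, \cite{CFST26}). None of these results covers all weights in all dimensions, even for $I=1$, and weighted hypersurfaces appear next to Problem~6 in the list of open problems of Xu and Zhuang \cite{XZ26}. We put the question in the following form.

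\begin{problem}\label{problem:main}
Find the largest number $\lambda_n$ such that $0<I\leq\lambda_na_0$ guarantees a compatible Sasaki-Einstein metric on $L_f$, for all weights and all $f$.
\end{problem}

The answer is $\lambda_n=\frac{n+1}{2}$, exactly half of the Lichnerowicz bound.

\begin{maintheorem*}
Let $n\geq 2$.
\begin{enumerate}
\item If $0<2I\leq(n+1)a_0$, then $(X,\Delta)$ is K-stable and $L_f$ has a compatible Sasaki-Einstein metric.
\item For every rational number $\lambda>\frac{n+1}{2}$ there are weights and a polynomial $f$ with $I=\lambda a_0$ such that $L_f$ has no compatible Sasaki-Einstein metric.
\end{enumerate}
\end{maintheorem*}

No assumption of generality or well-formedness is made. For instance, for $n\geq 3$ the theorem applies to every quasi-smooth Fano weighted hypersurface of index at most two, and for $n\geq5$ to every one of index at most three. The surfaces of degree $4k+2$ in $\mathbb{P}(2,2,2k,2k+1)$ studied by Park and Won \cite{PW19}, and those of degree $8k+4$ in $\mathbb{P}(2,4,4k,4k+1)$ studied by Jeong, Kim, Park and Won \cite{JKPW22}, have $n=2$, $I=3$ and $a_0=2$. They lie exactly on the boundary $2I=(n+1)a_0$.

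As in \cite{JKPW22}, we regard the hypersurface as a log Fano pair and estimate its $\delta$-invariant. One step refines basis type divisors along a divisor, as in \cite{AZ22}. We apply the refinement in the opposite direction, with $X$ as the divisor. If $\delta\leq1$, the results of \cite{LXZ22} provide an optimal valuation, and we extend it to $\mathbb{C}^{n+2}$, giving $f$ the least admissible value. If that value is small, the $\delta$-invariant of the weighted projective space gives a contradiction. If it is large, the degeneration of $\mathbb{C}^{n+2}$ carries a vector field with a pole, and the pole destabilizes the optimal degeneration of $X$.

\section{K\"ahler-Einstein metrics and K-stability}

By a \emph{graded domain} we mean a finitely generated domain $B=\bigoplus_{m\geq0}B_m$ with $B_0=\mathbb{C}$ and $B_m\neq0$ for all large $m$. If $k=\dim B$, then $\dim B_m\sim Cm^{k-1}$ for some $C>0$.

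All valuations below are valuations of the fraction field of the form $w=b\ord_F$, with $F$ a prime divisor on a smooth birational model and $b$ a positive rational number. They may take negative values on $B$. They are \emph{homogeneous}, that is, invariant under the $\mathbb{C}^*$-action given by the grading.

\begin{definition}
Let $\wt_m(w)$ be the maximum of $\sum_i w(s_i)$ over all bases $\{s_i\}$ of $B_m$. We set
\[\Sigma(w)=\dim B\cdot\lim_{m\to\infty}\frac{\wt_m(w)}{m\dim B_m}.\]
\end{definition}

The maximum is attained by the bases compatible with the filtration defined by $w$. The limit exists along sufficiently divisible $m$ by \cite{BJ20}. It then exists along all $m$, as one sees by multiplying by fixed homogeneous elements. Up to the factor $\dim B$, it is the asymptotic maximal order of basis type divisors along $w$.

We call a normal graded domain $B$ of dimension $n+1$ a \emph{Fano cone of index $I$} if $\Spec B$ is klt and its canonical module is generated by a form $\Omega$ of degree $I>0$. For $I>0$, the ring $P/(f)$ is an example. The log discrepancy of $w=b\ord_F$ is
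\[A(w)=b\,(1+\ord_F\Omega).\]

A Fano cone is the orbifold cone over a log Fano pair $(X,\Delta)$, where $X=\operatorname{Proj}B$ and $\Delta$ is the branch divisor (see \cite{Ko04}). There is an ample $\mathbb{Q}$-divisor $H$ with $-(K_X+\Delta)\sim_{\mathbb{Q}}IH$, and every non-zero $s\in B_m$ defines an effective $\mathbb{Q}$-divisor $D(s)\sim_{\mathbb{Q}}mH$. For a prime divisor $E$ over $X$, put
\[S(E)=\frac{1}{H^n}\int_0^\infty\vol(H-tE)\,dt.\]
The $\delta$-invariant of Fujita and Odaka (\cite{FO18}, \cite{BJ20}) is
\[\delta(X,\Delta)=\inf_E\frac{A_{X,\Delta}(E)}{I\,S(E)}.\]

\begin{theorem}[{\cite{FO18}, \cite{BJ20}, \cite{Be16}, \cite{LXZ22}}]\label{theorem:delta}
A log Fano pair is K-semistable if and only if $\delta\geq1$, and K-stable if and only if $\delta>1$. A Fano orbifold has an orbifold K\"ahler-Einstein metric if $\delta>1$, and has none if $\delta<1$.
\end{theorem}

Every homogeneous valuation $w$ is given on $B_m$ by $w(s)=b\ord_E(D(s))+\mu m$, for some $E$, some $b\geq0$ and some $\mu\in\mathbb{Q}$. In these terms
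\[A(w)=bA_{X,\Delta}(E)+\mu I,\qquad \Sigma(w)=(n+1)(bS(E)+\mu).\]
Consequently, if $g\in B_m$, $0\leq\gamma<I$, and $\left(X,\Delta+\frac{\gamma}{m}D(g)\right)$ is K-semistable, then every $w$ satisfies
\begin{equation}\label{equation:semistable}
A(w)-\frac{\gamma}{m}w(g)\geq\frac{I-\gamma}{n+1}\,\Sigma(w).
\end{equation}

We need the optimal degeneration of Liu, Xu and Zhuang in the language of cones. A bar denotes the initial form in an associated graded ring.

\begin{theorem}\label{theorem:optimal}
Let $R$ be a Fano cone of index $I$ whose pair $(X,\Delta)$ has $\delta=\delta(X,\Delta)\leq1$. Put $\theta=\frac{\delta I}{n+1}$. Then there are an integer-valued valuation $v$, non-negative on $R$, and a homogeneous element $g\in R$ of positive degree with $v(g)=0$, such that
\begin{enumerate}
\item $A(v)=\theta\,\Sigma(v)>0$;
\item $\bar R=\gr_vR$, graded by the degree of $R$, is a Fano cone of index $I$;
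\item $A(w)\geq\theta\,\Sigma(w)$ for every valuation $w$ of $\bar R$ with $w(\bar g)\geq0$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \cite[Theorem~1.2]{LXZ22}, some prime divisor $E$ over $X$ computes $\delta$. Take $m$ sufficiently divisible and $g\in R_m$ general, and put
\[\Delta'=\Delta+\frac{(1-\delta)I}{m}D(g).\]
The pair $(X,\Delta')$ is K-semistable. This is clear if $\delta=1$, and it is \cite[Theorem~1.8]{LXZ22} if $\delta<1$. The divisor $D(g)$ does not contain the center of $E$, so $E$ computes $\delta(X,\Delta')=1$. By \cite[Theorem~4.1]{BX19}, $E$ induces a special test configuration of $(X,\Delta')$ with Futaki invariant zero. By \cite[Lemma~3.1]{LWX21}, its central fiber $(X_0,\Delta_0')$ is K-semistable.

Define $v(s)=b\ord_E(D(s))$, with a positive integer $b$ that makes $v$ integer-valued. Then $v(g)=0$ and (1) holds. The Rees algebra
\[\mathcal{R}=\bigoplus_{j\in\mathbb{Z}}\{s\in R\mid v(s)\geq j\}\,\tau^{-j}\]
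is normal. Its spectrum $\mathcal{V}$ is the orbifold cone over the test configuration $(\mathcal{X},\Delta_{\mathcal{X}})$, taken after a base change of degree $b$. The pair $(\mathcal{X},\Delta_{\mathcal{X}}+X_0)$ is plt and its log canonical divisor is anti-ample over $\mathbb{A}^1$, so $(\mathcal{V},\{\tau=0\})$ is plt. Hence $\bar R=\mathcal{R}/\tau\mathcal{R}$ is normal and klt. Since $\{\tau=0\}$ is a principal prime divisor, $\Omega$ times a power of $\tau$ generates $\omega_{\mathcal{V}/\mathbb{A}^1}$. This gives (2).

By adjunction, the branch divisor of $\bar R$ is $\Delta_0=\Delta_{\mathcal{X}}|_{X_0}$, and $\Delta_0'=\Delta_0+\frac{(1-\delta)I}{m}D(\bar g)$. Thus (3) follows from \eqref{equation:semistable}.
\end{proof}

\section{Tools for the $\delta$-invariant}

Any two filtrations of a finite-dimensional vector space have a common compatible basis (\cite[Lemma~3.1]{AZ22}). We use this together with the following formula, valid for a graded domain $Q$ of dimension $n+2$ and an integer $e>0$:
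\begin{equation}\label{equation:sum}
\sum_{j\geq1}\dim Q_{m-je}\ \sim\ \frac{m\dim Q_m}{(n+2)e}.
\end{equation}

The first lemma is the refinement of Abban and Zhuang along a Cartier divisor of the cone.

\begin{lemma}\label{lemma:refinement}
Let $Q$ be a graded domain of dimension $n+2$, and let $T\in Q_d$ be such that $B=Q/TQ$ is a graded domain. Let $u$ and $w$ be valuations of $Q$ and $B$, respectively, with $u(s)\leq w(s\bmod T)$ for all homogeneous $s\in Q$. Then
\[\Sigma(u)\leq\Sigma(w)+\frac{u(T)}{d}.\]
Equality holds if every $B_m$ has a basis compatible with $w$ whose members lift to elements $s$ with $u(s)=w(s\bmod T)$.
\end{lemma}

\begin{proof}
Choose a basis of $Q_m$ compatible with $u$ and with the $T$-adic filtration. It consists of elements $T^js$, where for fixed $j$ the classes $s\bmod T$ form a basis of $B_{m-jd}$. Therefore
\[\wt_m(u)\leq\sum_{j\geq0}\wt_{m-jd}(w)+u(T)\sum_{j\geq1}\dim Q_{m-jd}.\]
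Under the last hypothesis, the lifts multiplied by powers of $T$ form a basis that gives equality. The first sum equals $\left(\frac{\Sigma(w)}{n+2}+o(1)\right)m\dim Q_m$, and the second is given by \eqref{equation:sum}.
\end{proof}

The next bound is a case of the toric formula of \cite{BJ20}. We prove it with initial monomials, in the manner of \cite{PW19}.

\begin{lemma}\label{lemma:toric}
If a valuation $u$ is non-negative on $P$, then $a_0\Sigma(u)\leq A(u)$, where $A(u)$ is the log discrepancy over $\mathbb{C}^{n+2}$.
\end{lemma}

\begin{proof}
Fix a monomial order, and choose a basis of $P_m$ that is compatible with $u$ and has distinct initial monomials. The product $\Pi$ of its members has initial monomial $\prod x_i^{b_i}$, where $b_i=\sum_{j\geq1}\dim P_{m-ja_i}$. By semicontinuity \cite{DK01}, the log canonical threshold of $\Pi$ at the origin is at least $1/\max b_i$. Since $\Pi$ is homogeneous, the same bound holds on all of $\mathbb{C}^{n+2}$. Thus $\wt_m(u)=u(\Pi)\leq A(u)\max b_i$, and \eqref{equation:sum} completes the proof.
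\end{proof}

A derivation $\xi$ of negative degree is locally nilpotent. We write $\deg_\xi s=\max\{j\mid\xi^js\neq0\}$, and we let $\ord_xs$ be the largest $j$ such that $x^j$ divides $s$. The following count is of the same kind as the Lichnerowicz obstruction.

\begin{lemma}\label{lemma:count}
Let $Q$ be a graded domain of dimension $n+2$. Let $\xi$ be a derivation of $Q$ of degree $-e<0$, let $x\in Q_c$ be non-zero with $c>0$, and let $\ell\geq0$. If a valuation $u$ satisfies $u(s)\geq\ord_xs-\ell\deg_\xi s$ for all homogeneous $s\neq0$, then
\[\Sigma(u)\geq\frac1c-\frac{\ell}{e}.\]
\end{lemma}

\begin{proof}
Choose a basis of $Q_m$ compatible with both $\ord_x$ and $\deg_\xi$. Exactly $\dim Q_{m-jc}$ of its members have $\ord_x\geq j$. The number of members with $\deg_\xi\geq j$ is the rank of $\xi^j$ on $Q_m$, which is at most $\dim Q_{m-je}$. Sum over $j\geq1$ and apply \eqref{equation:sum}.
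\end{proof}

\begin{lemma}\label{lemma:loss}
Let $U$ be a smooth variety and $v=b\ord_F$ a valuation with center on $U$. For every regular vector field $\zeta$ on $U$ and every rational function $s$, we have $v(\zeta s)\geq v(s)-A(v)$.
\end{lemma}

\begin{proof}
Let $\pi\colon Y\to U$ be a birational morphism from a smooth variety containing $F$. At the generic point of $F$, the determinant of $T_Y(-\log F)\to\pi^*T_U$ has value $A(v)$. By Cramer's rule, $\zeta$ is a section of $T_Y(-\log F)$ divided by this determinant. Sections of $T_Y(-\log F)$ do not decrease $v$.
\end{proof}

\section{Sasaki-Einstein links with $2I\leq(n+1)a_0$}

We return to the notation of the introduction and write $R=P/(f)$ and $f_i=\partial f/\partial x_i$. By Theorems~\ref{theorem:link} and~\ref{theorem:delta}, the two parts of the Main Theorem follow from the two statements below.

\begin{theorem}\label{theorem:stable}
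If $n\geq2$ and $0<2I\leq(n+1)a_0$, then $\delta(X,\Delta)>1$.
\end{theorem}

\begin{theorem}\label{theorem:sharp}
Let $n\geq2$ and let $\lambda>\frac{n+1}{2}$ be rational. For sufficiently large integers $p$, $q$ with $\frac pq=\lambda-\frac12$, the polynomial
\[f=x^2y+y^p+z_1^{2n-2}+\dots+z_{n-1}^{2n-2}+z_n^q\]
has $I=\lambda a_0$ and $\delta(X,\Delta)<1$.
\end{theorem}

Theorem~\ref{theorem:stable} is proved in the next section. The instability in Theorem~\ref{theorem:sharp} comes from a point of generalized Eckardt type; compare \cite{KW21} and \cite{CFST26}.

\begin{proof}[Proof of Theorem~\ref{theorem:sharp}]
The singularity is isolated. We have $\deg x=\frac{p-1}{2p}d$, $\deg y=\frac dp$, $\deg z_n=\frac dq$, and the degrees of $z_1,\ldots,z_{n-1}$ add up to $\frac d2$. Since $p>q$ and $p$ is large,
\[a_0=\frac dp,\qquad I=\frac{d}{2p}+\frac dq=\lambda a_0.\]

Let $u$ be the monomial valuation with $u(x)=-1$, $u(y)=2$ and $u(z_i)=0$. Then $u(f)=0$, and the initial form $f-y^p$ of $f$ is irreducible. Hence $u$ induces a valuation $v$ of $R$ with $\gr_vR=P/(f-y^p)$. The initial forms of $x,z_1,\ldots,z_n$ are algebraically independent, and
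\[\Omega=\frac{dx\wedge dz_1\wedge\dots\wedge dz_n}{x^2+py^{p-1}}.\]
It follows that $A(v)=-1+2=1$. By Lemma~\ref{lemma:refinement},
\[\frac{I}{n+1}\Sigma(v)\geq\frac{I}{n+1}\Sigma(u)=\frac{I}{n+1}\left(\frac{2}{\deg y}-\frac{1}{\deg x}\right)=\frac{2\lambda}{n+1}\cdot\frac{p-2}{p-1}.\]
For large $p$ this exceeds $A(v)$, so \eqref{equation:semistable} fails for $\gamma=0$.
\end{proof}

\section{Proof of Theorem~\ref{theorem:stable}}

Suppose that $\delta=\delta(X,\Delta)\leq1$. Let $v$, $g$, $\bar R$ and $\theta$ be as in Theorem~\ref{theorem:optimal}, and write $A=A(v)$. Our hypothesis gives
\begin{equation}\label{equation:theta}
0<\theta\leq\frac{a_0}{2}.
\end{equation}
Let $Z\subset V$ be the center of $v$. It is invariant under $\mathbb{C}^*$, and it is not the origin because $v(g)=0$. A homogeneous element of $R$ has value $0$ exactly when it does not vanish identically on $Z$. As $V$ is smooth away from the origin, we can fix an index $l$ with $v(f_l)=0$.

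\begin{lemma}\label{lemma:variable}
There is an index $k$ with $v(x_k)=0$ and $2a_k<d$.
\end{lemma}

\begin{proof}
The degree $d$ equals neither a weight $a_i$ nor a sum $a_i+a_j$ with $i\neq j$. Otherwise $I\geq na_0>\frac{n+1}{2}a_0$.

The gradient of $f$ does not vanish identically on the $x_i$-axis, so $f$ contains a monomial $x_i^ex_j$. If $2a_i\geq d$, the preceding observation forces this monomial to be $x_i^2$, so $2a_i=d$. The same observation shows that there is at most one such $i$. If the lemma were false, $Z$ would be the $x_i$-axis. But this axis does not lie in $V$.
\end{proof}

We now extend $v$ to $P$. The derivation $\partial=f_l^{-1}\,\partial/\partial x_l$ of $P[1/f_l]$ satisfies $\partial f=1$. Consider the Taylor expansion
\[P[1/f_l]\longrightarrow R[1/f_l][[T]],\qquad s\longmapsto\sum_{j\geq0}s_jT^j,\quad s_j=\frac{1}{j!}(\partial^js)|_V.\]
It identifies the $f$-adic completion of $P[1/f_l]$ with $R[1/f_l][[T]]$. It sends $f$ to $T$ and turns $\partial$ into $d/dT$. Since $v$ is non-negative on $R[1/f_l]$, for every rational $\nu>0$ the formula
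\[v_\nu(s)=\min_{j\geq0}\left(v(s_j)+j\nu\right)\]
defines a homogeneous valuation that is non-negative on $P$.

Put $U=\{f_l\neq0\}\subset\mathbb{C}^{n+2}$. The functions $(x_i)_{i\neq l}$ and $f=T$ make both $U$ and $(U\cap V)\times\mathbb{A}^1$ \'etale over $\mathbb{C}^{n+2}$. On the fiber product, along the diagonal copy of $U\cap V$, the valuation $v_\nu$ corresponds to the product of $v$ and $\nu\ord_T$. \'Etale maps preserve log discrepancies, so $v_\nu$ is divisorial and
\begin{equation}\label{equation:discrepancy}
A(v_\nu)=A+\nu.
\end{equation}

Let $K$ be the fraction field of $\bar R$. Taking initial terms of Taylor series embeds $Q_\nu=\gr_{v_\nu}P$ in $K[T]$, and the initial form of $f$ is $T$. Setting $T=0$ maps $Q_\nu$ into $\bar R$. We say that $\nu$ is \emph{admissible} if this map is surjective. The rings $Q_\nu/TQ_\nu$ and $\bar R$ both have the Hilbert function of $R$. Hence, for admissible $\nu$,
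\begin{equation}\label{equation:quotient}
Q_\nu/TQ_\nu\cong\bar R.
\end{equation}

\begin{lemma}\label{lemma:minimal}
There is a smallest admissible $\nu\geq A$. If it is greater than $A$, then $d/dT$ does not preserve $Q_\nu$.
\end{lemma}

\begin{proof}
Fix finitely many generators of $\bar R$, homogeneous with respect to both the degree and the value. Let $\sigma$ be one of them, of degree $m$ and value $\mu$. For $s\in P_m$ such that $s|_V$ has initial form $\sigma$, put
\[\nu(s)=\max\left\{A,\ \sup_{j\geq1}\frac{\mu-v(s_j)}{j}\right\}.\]
For $\nu\geq A$, the generator $\sigma$ lies in the image of $Q_\nu$ if and only if $\nu\geq\nu(s)$ for some such $s$. Each $v(s_j)$ is a non-negative integer or $\infty$, and only indices $j\leq\mu/A$ matter. So $\nu(s)$ takes finitely many values, all rational. The first assertion follows.

Suppose that $\nu>A$ is admissible and that $d/dT$ preserves $Q_\nu$. For $\phi(T)\in Q_\nu$, Taylor's formula gives
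\begin{equation}\label{equation:Taylor}
\phi(0)=\sum_{i\geq0}\frac{(-T)^i}{i!}\,\frac{d^i\phi}{dT^i},
\end{equation}
so $\bar R\subset Q_\nu$. Each generator $\sigma$ is then the $v_\nu$-initial form of some $s\in P_m$. This means that $v(s_j)+j\nu>\mu$ for all $j\geq1$, that is, $\nu(s)<\nu$. Hence $\nu$ is not the smallest.
\end{proof}

From now on, $\nu$ is the smallest admissible number with $\nu\geq A$, and $Q=Q_\nu$.

\begin{lemma}\label{lemma:large}
We have $\nu>A$.
\end{lemma}

\begin{proof}
By \eqref{equation:quotient}, equality holds in Lemma~\ref{lemma:refinement} for $v_\nu$ and $v$. Together with Lemma~\ref{lemma:toric} and \eqref{equation:discrepancy}, this gives
\[A+\nu\geq a_0\Sigma(v_\nu)=a_0\left(\Sigma(v)+\frac{\nu}{d}\right)>\frac{a_0}{\theta}A\geq2A,\]
where the last step is \eqref{equation:theta}.
\end{proof}

An element of $P$ whose restriction to $V$ has value $0$ has a $v_\nu$-initial form that does not involve $T$. In particular, $\bar f_l$, $\bar x_k$ and $\bar g$ belong to $Q\cap K$.

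\begin{lemma}\label{lemma:derivations}
The ring $Q$ is preserved by $\bar f_l\,\frac{d}{dT}$, and by $\bar x_k^M\frac{d}{dT}$ for some $M>0$.
\end{lemma}

\begin{proof}
Let $s\in P$ have value $\mu$ and initial form $\phi(T)$. The polynomial $\partial s/\partial x_l=f_l\,\partial s$ has value at least $\mu-\nu$, and its class in value $\mu-\nu$ is $\bar f_l\,\phi'(T)$. This proves the first claim.

Since the singularity is isolated, some power $x_k^M$ lies in the ideal $(f_0,\ldots,f_{n+1})$. So there is a polynomial vector field $\eta$ with $\eta f=x_k^M$. The derivation $\zeta=\eta-x_k^M\partial$ of $P[1/f_l]$ kills $f$. On the completion it therefore has the form $\sum_{j\geq0}T^j\zeta_j$, where the $\zeta_j$ are derivations of $R[1/f_l]$ acting on coefficients. Lemmas~\ref{lemma:loss} and~\ref{lemma:large} give
\[v_\nu(\zeta s)\geq\mu-A>\mu-\nu.\]
Hence the class of $\eta s\in P$ in value $\mu-\nu$ is $\bar x_k^M\phi'(T)$.
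\end{proof}

By \eqref{equation:quotient}, the graded domain $Q$ is finitely generated, normal and Gorenstein, because $\bar R$ is. Lemma~\ref{lemma:derivations} and \eqref{equation:Taylor} show that
\[Q[1/\bar x_k]=\bar R[1/\bar x_k][T].\]
Let $\Omega_Q$ and $\bar\Omega$ generate the canonical modules of $Q$ and $\bar R$. Then $\Omega_Q=\psi\,dT\wedge\bar\Omega$ for a unit $\psi$ of $\bar R[1/\bar x_k]$. The residue of $\Omega_Q/T$ along $T=0$ generates the canonical module of $\bar R$, so $\psi$ is a constant. We may therefore assume that
\begin{equation}\label{equation:form}
\Omega_Q=dT\wedge\bar\Omega.
\end{equation}

By Lemmas~\ref{lemma:minimal} and~\ref{lemma:large}, the rational vector field $d/dT$ is not regular on $\Spec Q$. As $Q$ is normal, it has a pole along a prime divisor. Let $\ell\geq1$ be the largest order of such a pole, attained along $\Gamma$. By Lemma~\ref{lemma:derivations}, $\Gamma$ is a component of $\{\bar x_k=0\}$.

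Let $w$ be the restriction of $\ord_\Gamma$ to $K$. It is homogeneous, and it is non-trivial since $w(\bar x_k)>0$. A non-trivial restriction of a divisorial valuation to a subfield is divisorial. Moreover $w(\bar g)\geq0$, because $\bar g\in Q$. Thus Theorem~\ref{theorem:optimal}~(3) applies to $w$.

\begin{lemma}\label{lemma:test}
We have $A(w)\leq1-\ell$. If $Q$ is preserved by a derivation $\xi=\chi\,\frac{d}{dT}$ of degree $-e<0$ with $\chi\in K^*$, then
\[\Sigma(w)\geq\frac{1}{a_k}-\frac{\ell}{e}.\]
\end{lemma}

\begin{proof}
Let $\pi$ be a local equation of $\Gamma$ at its generic point. There the vector field $\pi^\ell\,d/dT$ is regular and not divisible by $\pi$. It kills $\bar x_k$, which is a unit times a positive power of $\pi$. Hence it is tangent to $\Gamma$, that is, logarithmic.

The form $\Omega_Q/\pi$ generates the logarithmic $(n+2)$-forms along $\Gamma$. Contracting it with $\pi^\ell\,d/dT$ and using \eqref{equation:form}, we see that $\pi^{\ell-1}\bar\Omega$ is a logarithmic $(n+1)$-form that is not divisible by $\pi$. Write $w=b\ord_F$, with $F$ on a smooth model of $K$. Then $\bar\Omega=h\,\omega$, where $\omega$ generates the logarithmic $(n+1)$-forms along $F$ and $w(h)=A(w)$. The pull-back of $\omega$ is logarithmic along $\Gamma$. Therefore $\ell-1+A(w)\leq0$.

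For the second claim, extend $w$ to $K(T)$ by
\[u\Big(\sum_j c_jT^j\Big)=\min_j w(c_j).\]
Then $u(T)=0$, and Lemma~\ref{lemma:refinement} gives $\Sigma(w)\geq\Sigma(u)$. Since $\pi^\ell\,d/dT$ is logarithmic, $d/dT$ lowers $\ord_\Gamma$ by at most $\ell$. Let $\phi=\sum c_jT^j\in Q$ be non-zero. Applying \eqref{equation:Taylor} to $d^j\phi/dT^j$ expresses $c_j$ as a combination of the derivatives of $\phi$ of order at most $\deg_T\phi$, with coefficients in $\mathbb{C}[T]\subset Q$. Consequently,
\[u(\phi)\geq\ord_\Gamma\phi-\ell\deg_T\phi\geq\ord_{\bar x_k}\phi-\ell\deg_\xi\phi,\]
since $\deg_\xi=\deg_T$. Lemma~\ref{lemma:count} now gives the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:stable}]
By Theorem~\ref{theorem:optimal}~(3) and Lemma~\ref{lemma:test}, every derivation as in that lemma yields
\begin{equation}\label{equation:final}
1-\ell\geq\theta\left(\frac{1}{a_k}-\frac{\ell}{e}\right).
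\end{equation}

Suppose first that $\ell=1$. Then $\bar x_k\,d/dT$ has no pole along any divisor, so it preserves $Q$. It has $e=d-a_k$, and $d-a_k>a_k$ by Lemma~\ref{lemma:variable}. The right-hand side of \eqref{equation:final} is then positive, while the left-hand side is zero.

Hence $\ell\geq2$. We use the derivation $\bar f_l\,d/dT$ of Lemma~\ref{lemma:derivations}, for which $e=a_l\geq a_0$. By \eqref{equation:theta} and \eqref{equation:final},
\[1-\ell>-\frac{\theta\ell}{a_0}\geq-\frac{\ell}{2},\]
so $\ell<2$. This contradiction shows that $\delta(X,\Delta)>1$.
\end{proof}

\end{document}
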